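# The Heegaard Floer invariant of the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordered Heegaard Floer theory assigns to a surface the Fukaya categories of its symmetric powers. These are known to glue along intervals, by tensoring over a categorification of $\mathfrak{gl}(1|1)^+$. We construct and compute the monoidal category that plays this role for the circle. It categorifies $U_q(\mathfrak{sl}(1|1))$, with both $E$ and $F$, and its degree-zero part is the category of $\mathbb G_m$-equivariant sheaves on $\mathbb P^1$. It acts canonically at boundary circles, and tensoring over it glues surfaces along circles. The result is an open–closed field theory valued in monoidal categories and bimodule categories, defined on all cobordisms.

## 1. Introduction

### 1.1. What was known

A *marked surface* $\Sigma$ is a compact oriented surface without closed components, with a finite set $P$ of disjoint boundary intervals called *stops*. The rest of the boundary is *free*. Let $W_k(\Sigma)$ be the category of modules over the partially wrapped Fukaya category of $\mathrm{Sym}^k\Sigma$, and put $W(\Sigma)=\bigoplus_k W_k(\Sigma)$. When every boundary circle has a stop, these are the derived categories of the strands algebras of bordered Heegaard Floer theory [LOT, Za, Au].

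Each stop $z$ gives a functor $E_z:W_k\to W_{k+1}$, the product with an arc parallel to $z$. It satisfies $E_z^2=0$, so it defines an action of Khovanov's categorification $\mathcal U$ of $\mathfrak{gl}(1|1)^+$.

Douglas and Manolescu [DM] began the study of gluing for these categories, prompted by Nadler's question: *what is the Seiberg–Witten invariant of the circle?* The best previous results are as follows.

* Manion and Rouquier [MR] defined a tensor product $\circledast$ of $\mathcal U$-modules and showed that it computes gluing to an open pair of pants.
* Shende and Zhou [SZ] proved that $W$ glues along arbitrary intervals by tensoring over $\mathcal U$. Thus $W$ is an *open* field theory.
* Manion [Ma1] argued that the circle should carry both $E$ and $F$. He defined such operators on the vector spaces $\wedge^*H_1(\Sigma,P)$ and proved a circle gluing theorem for these spaces. He proposed categorifying them, and also finding a categorification with $EF+FE\neq0$.
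* Categorical actions of both $E$ and $F$ were known for special surfaces [Ti, EPV]. Tian's work already associates $\mathfrak{sl}(1|1)$ with an annulus.
* Barkan, Steinebrunner and Zhang [BSZ] showed abstractly that an open field theory extends to those open–closed cobordisms in which every component has incoming or free boundary. The circle goes to a Hochschild homology object. This general result does not compute that object in our setting.

To my knowledge, neither the value of the circle nor a circle gluing theorem was known at the categorical level. We supply both.

### 1.2. Results

**Definition 1.1.** An object $E$ of a stable monoidal category is *spherical* if $E^2=0$, it has a right dual $F$, and the objects $T,S$ in the triangles
$$EF\xrightarrow{\epsilon}1\xrightarrow{y}T,\qquad S\xrightarrow{x}1\xrightarrow{\eta}FE$$
are invertible. Here $\eta,\epsilon$ are the unit and counit. Put $K=ST$.

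For graded endofunctors, these are the spherical complexes of [CDW].

**Theorem A (the circle).** *There is a universal monoidal category $\mathcal G$ containing a spherical object $E$. It is graded by $\deg E=1$ and concentrated in degrees $-1,0,1$. With $X=[\mathbb P^1/\mathbb G_m]$, left multiplication by $E$ on $\mathcal G$ is the complex*
$$\mathrm{QCoh}(B\mathbb G_m)\xrightarrow{\ i_{0*}\ }\mathrm{QCoh}(X)\xrightarrow{\ i_\infty^*\ }\mathrm{QCoh}(B\mathbb G_m).\tag{1}$$
*The equivalence $\mathcal G_0\simeq \mathrm{QCoh}(X)$ is monoidal. Over a field, the Grothendieck ring of compact objects is*
$$K_0(\mathcal G)=\mathbb Z[K^{\pm1}]\langle E,F\rangle/(E^2,\ F^2,\ EF+FE-(1-K)).$$

This ring is an integral form of $U_q(\mathfrak{sl}(1|1))$, after adjoining a square root of $K$ and rescaling $F$.

To glue along circles we must keep track of $K$. We therefore also use an $H_1(\Sigma)$-graded refinement $Z(\Sigma,d)$ of $W(\Sigma)$, constructed in §2.3. It has one degree $n_z$ for each stop. For connected $\Sigma$, each graded piece carries an action of $H_1(\Sigma;\mathbb Z)$ with coinvariants $W_{d+\sum n_z}(\Sigma)$.

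**Theorem B (both $E$ and $F$).** *Choose boundary circles of $\Sigma$ that each carry exactly one stop.*

1. *On both $W(\Sigma)$ and $Z(\Sigma,d)$, the $\mathcal U$-actions at these stops extend uniquely to $\mathcal G$-actions that commute with each other and with the remaining $\mathcal U$-actions. Each may be taken to be a left or a right action.*
2. *On $W(\Sigma)$ one has $K\simeq\mathrm{id}$.*
3. *If every boundary circle has a stop, the functors $E,F$ on $W(\Sigma)$ categorify Manion's operators on $\wedge^*H_1(\Sigma,P;\mathbb F_2)$.*

An open–closed cobordism $\Sigma$ without closed components determines a marked surface $\Sigma^\circ$. Its stops are the incoming and outgoing intervals, together with one short interval in each incoming or outgoing circle.

**Theorem C (gluing along circles).** *There is a symmetric monoidal functor $\mathbf Z$ from the whole open–closed cobordism category of [LP] to graded monoidal categories and equivalence classes of graded bimodule categories, such that*
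$$\mathbf Z(\text{interval})=\mathcal U,\qquad \mathbf Z(S^1)=\mathcal G.$$
*On a cobordism without closed components, $\mathbf Z(\Sigma)$ is $Z(\Sigma^\circ,0)$ up to a shift of degree. In particular, gluing along any union of circles and intervals is computed by tensoring over the corresponding copies of $\mathcal G$ and $\mathcal U$.*

Section 6 deduces circle gluing and hole filling formulas for the unrefined categories $W$. It also shows that the graded $\mathcal G$-modules are exactly the complexes that are central for $\circledast$. This is the role Manion predicted for the Drinfeld double.

**Scope.** Theorem A holds over any commutative dg ring. The geometric results use ungraded $\mathbb F_2$ coefficients, as in [MR]. As in [Ma1], the field theory takes values in equivalence classes of bimodules. It assigns categories to closed surfaces, but we do not identify these with Fukaya categories.

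**Method.** The key point is that extending an action from $\mathcal U$ to $\mathcal G$ is a *property* of the action, which removes all coherence problems. We verify the property by rotating a boundary circle. This step adapts the four-periodicity criterion of [HLS, DKSS] and Sylvan's swappable stops [Sy]. We then identify $\mathcal G$ with the invariant of the annulus, which is the Cardy condition of open–closed field theory. Circle gluing then reduces to interval gluing. Theorem A is an analogue for complexes of the description of spherical functors in [GHM]; see also [AG].

## 2. The open theory

### 2.1. Conventions

Fix a commutative dg ring $R$ and put $\mathcal V=\mathrm{Mod}_R$. A *category* is a presentable stable $R$-linear $\infty$-category. Functors are $R$-linear and preserve colimits. An *algebra* is a monoidal category in this sense. A category is *free on a quiver* if functors out of it are the same as diagrams of that shape.

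In §3, $R$ is arbitrary. Whenever surfaces appear, $R=\mathbb F_2[\hbar^{\pm1}]$ with $|\hbar|=1$. Then $\mathcal V$ consists of differential $\mathbb F_2$-vector spaces, and shifts are trivial.

The trace of an $\mathcal A$-bimodule is $\mathrm{Tr}_{\mathcal A}N=N\otimes_{\mathcal A\otimes\mathcal A^{op}}\mathcal A$. Relative tensor products are a special case. For an algebra map $\mathcal A\to\mathcal B$ and an $(\mathcal A,\mathcal B)$-bimodule $N$, cyclicity of the trace gives
$$\mathrm{Tr}_{\mathcal B}(\mathcal B\otimes_{\mathcal A}N)\simeq \mathrm{Tr}_{\mathcal A}N.\tag{2}$$

In the target of Theorem C, algebras are graded by lattices, and a bimodule has separate degrees for its two actions. A trace is then graded by the sum of the two contracted degrees. We write $\mathrm{Tr}^0$ for the part where this sum vanishes. Composition is given by $\mathrm{Tr}^0$, and the identity bimodule is $(\mathrm{Id}_{\mathcal A})_{i,j}=\mathcal A_{i+j}$.

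Let $\mathcal U=\mathcal V\oplus\mathcal V E$ be the quotient of the free algebra $\mathcal V[E]$ by $E^2$. Algebra maps $\mathcal U\to\mathcal B$ are the same as square-zero objects of $\mathcal B$. In particular, left and right $\mathcal U$-modules are the same thing. A *complex* is a graded $\mathcal U$-module. Since $\mathcal U\otimes_{\mathcal V[E]}\mathcal U\simeq\mathcal U$, traces over $\mathcal U$ can be computed over the free algebra:
$$\mathrm{Tr}_{\mathcal U}N=\mathrm{coeq}(E_{\rm left},E_{\rm right}:N\rightrightarrows N).\tag{3}$$

### 2.2. The geometric input

We use the following known results.

**(W1)** [SZ, Theorem 1.5 and the discussion following it.] The assignment $W$ takes disjoint unions to tensor products. It is functorial for diffeomorphisms and sectorial inclusions of marked surfaces. One has $W_0=\mathcal V$, with generator $1$. The strip has $W=\mathcal U$, and inserting strips at the stops makes $W(\Sigma)$ a $\mathcal U^{\otimes P}$-module.

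**(W2)** [SZ, Theorem 1.8.] If $\bar\Sigma$ is obtained by gluing two stops of $\Sigma$, then $W(\bar\Sigma)\simeq\mathrm{Tr}_{\mathcal U}W(\Sigma)$. The equivalence is induced by inclusions, so it respects the grading and the other actions. For self-gluing, apply the cited theorem to $\Sigma$ and a strip.

For stops $z,w$ we abbreviate $E_z1$ to $z$, and $E_zE_w1$ to $zw$.

**(W3)** [Au, DJL, SZ.] The disc with one stop has $W=W_0$. Let $\Delta$ be the disc with three stops $a,b,c$ in cyclic order, and put $\mathcal T=W(\Delta)$. Then:

* $\mathcal T_1$ is free on an arrow $a\to b$ with cone $c$, and likewise after cyclic permutation;
* $\mathcal T_2=\mathcal V$, with generator $ab\simeq bc\simeq ca$;
* $\mathcal T_k=0$ for $k>2$.

### 2.3. The refinement $Z$

A *polygon* is a marked disc. For a polygon $\Pi$ and an integer $d$, define a $\mathbb Z^P$-graded $\mathcal U^{\otimes P}$-module by
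$$Z(\Pi,d)_n=W_{d+\sum n_z}(\Pi).$$
Here $E_z$ raises $n_z$ by one.

Now let $\Sigma$ be any marked surface and $d\in H_0(\Sigma;\mathbb Z)$. Cut $\Sigma$ into polygons $\Pi_v$ along disjoint arcs with endpoints on the free boundary. Each arc produces two new stops. Lift $d$ to integers $d_v$. Define $Z(\Sigma,d)$ by applying $\mathrm{Tr}^0_{\mathcal U}$, once for each arc, to $\bigotimes_vZ(\Pi_v,d_v)$.

**Proposition 2.1.** *Up to equivalence of graded $\mathcal U^{\otimes P}$-modules, $Z(\Sigma,d)$ is independent of choices. It is invariant under diffeomorphisms, including those that permute stops. Gluing two stops corresponds to $\mathrm{Tr}^0_{\mathcal U}$. For connected $\Sigma$, the group $H_1(\Sigma;\mathbb Z)$ acts on $Z(\Sigma,d)_n$ with coinvariants $W_k(\Sigma)$, where $k=d+\sum n_z$.*

*Proof.* Moving one unit of degree across an arc only reindexes the direct sums in the corresponding trace. So the lift of $d$ does not matter.

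For two distinct polygons glued along a side, (W2) gives
$$\mathrm{Tr}^0_{\mathcal U}\big(Z(\Pi,d)\otimes Z(\Pi',d')\big)\simeq Z(\Pi\cup\Pi',d+d').$$
Hence inserting an arc does not change $Z$. Any two systems of arcs cutting $\Sigma$ into polygons are related by isotopies, insertions and deletions [Hat]. This proves independence and diffeomorphism invariance. For the gluing statement, include the glued stop in the system of arcs.

Let $\Gamma$ be the graph dual to the system. By (3), $W_k(\Sigma)$ is a colimit over a category with objects $(J,D)$. Here $J$ is a set of edges, and $D$ is an integer function on vertices with $|J|+\sum D_v=k$. The term at $(J,D)$ is $\bigotimes W_{D_v}(\Pi_v)$. Each $e\in J$ gives two arrows, which remove $e$ and add one to $D$ at an endpoint of $e$.

Similarly, $Z(\Sigma,d)_n$ is a colimit over pairs $(J,m)$. Here $m$ labels half-edges by integers, and the two labels on an edge sum to $-1$ for edges in $J$ and to $0$ otherwise. This diagram is pulled back from the first by
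$$D_v=d_v+\sum_{z\text{ at }v}n_z+\sum_{h\text{ at }v}m_h .$$
The group of cycles $H_1(\Gamma)=H_1(\Sigma)$ acts freely and transitively on the labelings over each $(J,D)$. So the second index category is a Galois cover of the first, which proves the last claim. ∎

## 3. The monoidal category $\mathcal G$

### 3.1. Formal properties

**Lemma 3.1.** *There is a graded algebra $\mathcal G$ such that algebra maps $\mathcal G\to\mathcal B$ are the same as spherical objects of $\mathcal B$. For graded $\mathcal B$, graded maps correspond to spherical objects of degree one.*

*Proof.* Small idempotent-complete stable $R$-linear graded monoidal categories form a presentable $\infty$-category. Consider the functor sending such a category to its space of spherical objects of degree one.

It preserves limits, because vanishing, invertibility and dualizability are detected componentwise in a limit [HA, 4.6.1.11]. It preserves filtered colimits, because these conditions are witnessed by finitely many objects, morphisms and equations in the homotopy category. It is therefore corepresentable [HTT, 5.5.2.7]. Let $\mathcal G$ be the Ind-completion of the corepresenting object.

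The universal property passes to presentable targets, which are filtered unions of small full monoidal subcategories. For ungraded $\mathcal B$, apply it to the graded algebra that equals $\mathcal B$ in every degree. ∎

**Lemma 3.2 (uniqueness).** *Let $\mathcal R$ be a tensor product of $r$ algebras, each equal to $\mathcal U$, $\mathcal G$ or $\mathcal G^{op}$. An action of $\mathcal U^{\otimes r}$ extends to $\mathcal R$ in at most one way, up to contractible choice. Every $\mathcal U^{\otimes r}$-linear equivalence between $\mathcal R$-modules is $\mathcal R$-linear. The same holds for graded modules.*

*Proof.* We must show that restriction is an inclusion of components on spaces of modules. It suffices to change one tensor factor at a time. Let $\mathcal R'$ be the product of the other factors, and fix an $\mathcal R'$-module $M$.

The compatible $\mathcal U$-actions on $M$ form the space of square-zero objects of $\mathrm{End}_{\mathcal R'}(M)$. The compatible $\mathcal G$-actions form the union of those components that are spherical. For $\mathcal G^{op}$, use the opposite monoidal structure. In the graded case, use the graded endomorphism algebra. ∎

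**Lemma 3.3.** *Let $\Psi:M\to N$ be a functor between $\mathcal G$-modules, with an equivalence $\theta:E\Psi\simeq\Psi E$. If the mate $\Psi F\to F\Psi$ of $\theta$ is invertible, then $\theta$ extends to a $\mathcal G$-linear structure on $\Psi$.*

*Proof.* As an object of the arrow category, $\Psi$ has endomorphism algebra
$$\mathrm{End}(\Psi)=\mathrm{End}(M)\times_{\mathrm{Fun}(M,N)}\mathrm{End}(N).$$
By the calculus of mates [Hau], the object $(E,E,\theta)$ has a right dual exactly when both components do and the mate is invertible. Its square vanishes and its two twists are invertible, since this holds in both components. So it defines an algebra map $\mathcal G\to\mathrm{End}(\Psi)$. The resulting actions on $M$ and $N$ are the given ones, by Lemma 3.2. ∎

### 3.2. Proof of Theorem A

For any spherical object, $F^2=0$, since $F^2$ is dual to $E^2$. Multiplying the triangles of Definition 1.1 on the left by $E$ and $F$ respectively shows that
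$$Ey\ \text{ and }\ Fx\ \text{ are invertible.}\tag{4}$$

**Step 1: a module.** Let $\mathbb B$ be the complex (1), in degrees $-1,0,1$. The right adjoints of its differentials are $i_0^!$ and $i_{\infty*}$. Write $D_0,D_\infty$ for the two fixed points, regarded as divisors.

On $\mathbb B_0$ we have
$$T=-\otimes\mathcal O(D_0),\qquad S=-\otimes\mathcal O(-D_\infty),$$
and $y,x$ are the canonical maps. On $\mathbb B_{-1}$, the twist $T$ is the identity and $S$ is tensoring with the normal line, shifted by $-2$. On $\mathbb B_1$, the twist $S$ is the identity and $T$ is tensoring with the conormal line, shifted by $2$.

Thus $\mathbb B$ is a $\mathcal G$-module. Define $\Phi:\mathcal G\to\mathbb B$ by $g\mapsto g\cdot\mathcal O$. We construct an inverse.

**Step 2: generators.** Put $\alpha_m=K^m\mathcal O=\mathcal O(mD_0-mD_\infty)$ and $\beta_m=T\alpha_m$. These are all the equivariant forms of $\mathcal O$ and $\mathcal O(1)$, so they generate $\mathbb B_0$.

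The invariant cohomology of $\mathcal O(rD_0+sD_\infty)$ is $R$ if $r,s\ge0$, is $R[-1]$ if $r,s<0$, and vanishes otherwise. It follows that $\mathbb B_0$ is free on the zigzag quiver
$$\cdots\ \alpha_m\xrightarrow{\,y_m\,}\beta_m\xleftarrow{\,x_m\,}\alpha_{m+1}\xrightarrow{\,y_{m+1}\,}\beta_{m+1}\ \cdots\tag{5}$$
Here $y_m$ is $y$ evaluated at $\alpha_m$, and $x_m$ is $x$ evaluated at $\beta_m$. The categories $\mathbb B_{-1}$ and $\mathbb B_1$ are free on the sets of objects $o_m=F\alpha_m$ and $\omega_m=E\beta_m$. The differential is determined by
$$Eo_m=\mathrm{fib}(y_m),\qquad E(y_m):E\alpha_m\xrightarrow{\ \sim\ }\omega_m,\qquad E(x_m)=0.\tag{6}$$

By freeness we can define $\Psi:\mathbb B\to\mathcal G$ by
$$o_m\mapsto FK^m,\qquad\alpha_m\mapsto K^m,\qquad\beta_m\mapsto TK^m,\qquad\omega_m\mapsto ETK^m,$$
$$y_m\mapsto yK^m,\qquad x_m\mapsto xTK^m.$$

**Step 3: $\Psi$ is $\mathcal G$-linear.** We check the hypothesis of Lemma 3.3 for each differential.

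For the first differential,
$$\Psi(Eo_m)=\mathrm{fib}(yK^m)=EFK^m=E\Psi(o_m).$$
This defines $E\Psi\simeq\Psi E$ on $\mathbb B_{-1}$, and it identifies $\Psi(\epsilon_{\alpha_m})$ with $\epsilon K^m$. Hence the mate $\Psi F\to F\Psi$ on $\mathbb B_0$ is the identity at each $\alpha_m$. Both $\Psi F$ and $F\Psi$ invert $x_m$, by (4). So the mate is also invertible at each $\beta_m$, and hence everywhere.

For the second differential, start from
$$\Psi(F\omega_m)=\mathrm{cone}(xTK^m)=FETK^m=F\Psi(\omega_m).$$
This defines $\Psi F\simeq F\Psi$ on $\mathbb B_1$, and it identifies $\Psi(\eta_{\beta_m})$ with $\eta TK^m$. Its mate $\theta:E\Psi\to\Psi E$ on $\mathbb B_0$ is therefore the identity at each $\beta_m$. Both functors invert $y_m$, by (4), so $\theta$ is an equivalence. The mate of $\theta$ is the equivalence we started from.

Finally, $E\Psi=0$ on $\mathbb B_1$ and $F\Psi=0$ on $\mathbb B_{-1}$, because $E^2=F^2=0$. These are the remaining conditions, so Lemma 3.3 applies.

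**Step 4: conclusion.** The functor $\Psi\Phi$ is $\mathcal G$-linear and fixes $1$, so it is the identity. The functor $\Phi\Psi$ fixes the generating objects and arrows, so it is the identity too. Hence $\Phi$ is an equivalence.

The adjunctions in (1) are $\mathrm{QCoh}(X)$-linear, by the projection formula. So the action gives a monoidal functor
$$\mathcal G_0\to\mathrm{End}_{\mathrm{QCoh}(X)}(\mathbb B_0)=\mathrm{QCoh}(X).$$
Its underlying functor is $\Phi$, so it is a monoidal equivalence.

Over a field, Step 2 shows that $K_0(\mathcal G)$ has basis $F,1,T,E$ over $\mathbb Z[K^{\pm1}]$. In this ring, $T=1-EF$ and
$$K=(1-FE)(1-EF)=1-EF-FE,$$
which commutes with $E$ and $F$. The ring presented in Theorem A therefore maps to $K_0(\mathcal G)$. It is spanned over $\mathbb Z[K^{\pm1}]$ by $F,1,EF,E$, and these map to a basis. So the map is an isomorphism. ∎

## 4. Boundary circles carry actions of $\mathcal G$

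### 4.1. Splitting a stop

Let $\mathcal R$ be an algebra. In this subsection *linear* means $\mathcal R$-linear, and modules may be graded.

For a linear functor $E:M'\to M$, let $L(E)$ be the $\mathcal R$-module of triples
$$(u\in M,\ v\in M',\ \phi:Ev\to u).$$
Define linear functors
$$j(u)=(u,0,0),\qquad i_a(v)=(0,v,0),\qquad i_c(v)=(Ev,v,\mathrm{id}),$$
$$p(u,v,\phi)=u,\qquad r(u,v,\phi)=v,\qquad q(u,v,\phi)=\mathrm{cone}\,\phi .$$
The first three are fully faithful, and there are linear adjunctions
$$q\dashv j\dashv p,\qquad i_c\dashv r\dashv i_a.\tag{7}$$
Let $\mathcal Y,\mathcal X_a,\mathcal X_c$ be the images of $j,i_a,i_c$. Then $p$ is the quotient by $\mathcal X_a$, $q$ is the quotient by $\mathcal X_c$, and $\mathcal Y=\mathcal X_c^\perp$.

**Lemma 4.1.** *Let $E$ be a square-zero linear endofunctor of $M$. Tensoring along the side $b$ of the triangle gives $\mathcal T\otimes_{\mathcal U}M\simeq L(E)$. The other two sides act by*
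$$E_a\simeq i_ap,\qquad E_c\simeq i_cq.$$
*If $M$ is a complex, the part of degree $n$ is $L(E:M_{n-1}\to M_n)$.*

*Proof.* By (3) and (W3), the tensor product is the colimit of
$$M\xleftarrow{E}M\xrightarrow{b\otimes-}\mathcal T_1\otimes M\xleftarrow{1\otimes E}\mathcal T_1\otimes M\xrightarrow{E_b\otimes1}M\xleftarrow{E}M\to0.$$

Consider the pushout of the first three terms. It is the pullback along the right adjoints, which need not preserve colimits. Since $\mathcal T_1$ is free on $b\to c$, this pullback consists of triples $(u,v,v\to E^Ru)$. So it is $L(E)$. The functors $1\otimes-$ and $c\otimes-$ are left adjoint to $p$ and $r$, so they are $j$ and $i_c$. The functor $a\otimes-$ is the cone of $jE\to i_c$, which is $i_a$.

The functor $E_b:\mathcal T_1\to\mathcal T_2$ is the quotient by $b$. So the remaining terms only impose the vanishing of the objects $b\otimes Em\simeq j(E^2m)$ and $a\otimes E^2m$. These already vanish.

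We have $E_aj=i_a$ and $E_cj=i_c$, and hence $E_ai_a=E_ci_c=0$. Apply $E_a$ to the triangle $jp\to\mathrm{id}\to i_ar$, and $E_c$ to the triangle $i_cr\to\mathrm{id}\to jq$. This gives the two formulas. ∎

**Lemma 4.2.** *Let $E:M'\to M$ be linear. Suppose a linear autoequivalence $\rho$ of $L(E)$ exchanges $\mathcal X_a$ and $\mathcal X_c$. Then $E$ has linear left and right adjoints, and the twists of both adjunctions are invertible.*

*Proof.* Transporting (7) by $\rho$ shows that $i_a$ has a linear right adjoint and $i_c$ has a linear left adjoint. We have $E\simeq qi_a\simeq pi_c$, since shifts are trivial. So $E$ has right adjoint $F=i_a^Rj$ and left adjoint $F'=i_c^Lj$.

From the definition of $L(E)$,
$$i_a^R(u,v,\phi)=\mathrm{fib}(v\to Fu),\qquad p^R(u)=(u,Fu,\epsilon).$$
Therefore
$$S=i_a^Ri_c,\qquad T=qp^R.\tag{8}$$

The functor $i_c^R=r$ restricts to an equivalence on $\mathcal X_a$. Transporting by $\rho$, the functor $i_a^R$ restricts to an equivalence on $\mathcal X_c$. So $S$ is invertible.

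The quotient by $\mathcal X_a$ restricts to an equivalence on $\mathcal Y=\mathcal X_c^\perp$. Transporting by $\rho$, the quotient $q$ by $\mathcal X_c$ restricts to an equivalence on $\mathcal X_a^\perp$. This subcategory is the image of the fully faithful functor $p^R$. So $T$ is invertible.

The twists of $F'\dashv E$ are $\mathrm{fib}(1\to EF')$ and $\mathrm{cone}(F'E\to1)$. They are left adjoint to $T$ and $S$, so they are invertible too. ∎

### 4.2. Proof of Theorem B(1)

Uniqueness is Lemma 3.2. We prove existence one circle at a time. Let $z$ be the only stop on a boundary circle $C$. Let $\mathcal R$ be the tensor product of the algebras already acting at the other stops.

Attach $\Delta$ to $z$ along its side $b$, obtaining a surface $\Sigma^+$. The circle $C$ is replaced by a circle with exactly two stops, $a$ and $c$. A half-rotation supported in a collar of this circle exchanges $a$ and $c$ and fixes every other stop.

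Put $M=Z(\Sigma,d)$, regarded as a complex of $\mathcal R$-modules through the degree $n_z$. By Proposition 2.1 and Lemma 4.1,
$$Z(\Sigma^+,d)_{n_a,n_c}=L(E:M_{n-1}\to M_n),\qquad n=n_a+n_c .$$
The images of $E_a$ and $E_c$ in this category are $\mathcal X_a$ and $\mathcal X_c$.

The half-rotation gives an equivalence from the $(n,0)$ piece to the $(0,n)$ piece that exchanges these two images. It commutes with the $\mathcal U$-actions at the other stops, so it is $\mathcal R$-linear by Lemma 3.2. By Lemma 4.2, $E_z$ is spherical in the graded algebra $\mathrm{End}_{\mathcal R}(M)$ and in its opposite. This gives the left and the right action of $\mathcal G$.

For $W(\Sigma)$ the argument is the same, using $W(\Sigma^+)=L(E_z)$. ∎

### 4.3. Proof of Theorem B(2)

On $W(\Sigma^+)$, Lemma 4.1 and (7) give
$$E_c^R\simeq jr\simeq E_a^L.\tag{9}$$
Here the half-rotation $\rho$ is a single autoequivalence exchanging $E_a$ and $E_c$. Conjugating (9) by it gives $E_a^R\simeq E_c^L$. By (8),
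$$TS=q\,p^R\,i_a^R\,i_c=qE_a^Ri_c\simeq qE_c^Li_c=(qq^L)(i_c^Li_c)\simeq\mathrm{id}.$$
The last step holds because $i_c$ is fully faithful, and so is $q^L$, since $q^R=j$ is. Thus $S\simeq T^{-1}$ and $K\simeq \mathrm{id}$. ∎

### 4.4. Proof of Theorem B(3)

Put $H=H_1(\Sigma,\partial_{\rm free}\Sigma;\mathbb F_2)$. We first recall the map $\chi:\wedge^*H\to K_0(W(\Sigma))$ that sends a wedge of disjoint arcs to their product.

For a polygon, $H$ is generated by the stops, with the single relation that their sum is zero. This relation holds in $K_0(W_1)$, as one sees by triangulating. The $E_z$ commute and square to zero, so applying them to $1$ defines $\chi$. For general $\Sigma$, the map descends from a polygon decomposition by (W2). It is unchanged by inserting an arc, so it is independent of choices and natural under diffeomorphisms.

When every boundary circle has a stop, $\chi$ is the standard identification of $\wedge^*H$ with the Grothendieck group of twisted complexes over the strands algebra [Au, Pe, Ma2].

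By construction, $E_z$ acts by wedge product with $[z]$. To compute $F$, note that the group for $\Sigma^+$ is $H\oplus\mathbb F_2[a]$. By (9), the functor $E_c^R$ kills $j(u)$ and sends $E_aj(u)$ to $j(u)$. So it acts by contraction with the functional that counts endpoints on the new free arc between $a$ and $c$.

Conjugating by $\rho$, the functor $E_a^R$ acts by contraction with the count of endpoints on the other free arc of that circle. On $H$, this count is the intersection number with $C$. Now $E=qE_aj$ gives $F=pE_a^Rj$. Hence $F$ acts by contraction with $[C]$.

Finally, $H$ is dual to $H_1(\Sigma,P;\mathbb F_2)$. The resulting isomorphism
$$\wedge^kH\cong\wedge^{\dim H-k}H_1(\Sigma,P;\mathbb F_2)$$
exchanges wedge products and contractions. So $E_z$ becomes contraction with the boundary coefficient at $z$, and $F$ becomes wedge product with $[C]$. These are the operators of [Ma1, §2.2]. ∎

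## 5. The annulus is $\mathcal G$

Let $A$ be the annulus with one stop on each boundary circle. Glue triangles with sides $a,b,c$ and $a',b',c'$ along $b=b'$. The result is a square $\square$ in which $a$ is opposite $a'$. Gluing $a$ to $a'$ gives $A$, with stops $c$ and $c'$.

Take copies of $W(\square)$ indexed by $m\in\mathbb Z$. Let $\widetilde W(A)$ be the coequalizer that imposes
$$(E_aw)_{m+1}\simeq(E_{a'}w)_m\qquad\text{for }w\in W(\square).$$
Translation in $m$ acts on it with coinvariants $W(A)$. By definition,
$$Z(A,1)_{i,j}=\widetilde W_{1+i+j}(A).$$

**Proposition 5.1.** *There is an equivalence of $\mathcal U$-bimodules $\mathcal G\simeq\widetilde W(A)$ raising degree by one. Hence $Z(A,1)\simeq\mathrm{Id}_{\mathcal G}$ as graded $\mathcal G$-bimodules.*

*Proof.* **The square.** Apply Lemma 4.1 with $M$ the invariant of the primed triangle. The category $W_1(\square)$ is free on the quiver $a\to b\leftarrow a'$, and the two arrows have cones $c$ and $c'$.

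The category $W_2(\square)$ is generated by the compact exceptional objects
$$aa'=i_a(a'),\qquad ab=i_a(b'),\qquad ba'=j(b'a').$$
In general, $\mathrm{Hom}(ju,i_av)=0$ and $\mathrm{Hom}(i_av,ju)\simeq\mathrm{Hom}(Ev,u)$. Also $\mathrm{Hom}(b',a')=0$. So $ab$ and $ba'$ are orthogonal to each other, and neither has a nonzero morphism to $aa'$. Thus $W_2(\square)/\langle aa'\rangle$ is free on the two objects $ab$ and $ba'$.

The category $W_3(\square)$ is generated by $E_aE_{a'}b$, and the higher degrees vanish.

**The coequalizer.** In degree $0$, it is free on the objects $o_m=1_m$.

In degree $1$, it is free on the quiver (5), with
$$\alpha_m=a_m=a'_{m-1},\qquad\beta_m=b_m.$$

The image of $E_aE_{a'}$ vanishes in the coequalizer, because $(E_aE_{a'}w)_{m+1}\simeq(E_{a'}^2w)_m=0$. So degree $3$ vanishes, and in degree $2$ we may replace $W_2(\square)$ by its quotient by $aa'$.

After this replacement, both $E_a$ and $E_{a'}$ factor through $W_1(\square)/\langle a,a'\rangle=\mathcal Vb$. A coequalizer is unchanged when its source is replaced by a localization through which both arrows factor. Hence degree $2$ is free on the objects
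$$\omega_m=(ab)_m=(ba')_{m-1}.$$

**The left action.** We have $E_co_m=c_m\simeq\mathrm{fib}(y_m)$. Since $E_c^2=0$, the map $E_c(y_m)$ is invertible. By (W3),
$$E_c\alpha_m=(ca)_m\simeq(ab)_m=\omega_m.$$
The map $E_c(x_m):\omega_{m+1}\to\omega_m$ is zero by orthogonality. This matches (6). So $(\widetilde W(A),E_c)$ is the complex $\mathbb B$ shifted by one, and in particular it is a $\mathcal G$-module.

**The right action.** By Theorem B for $Z(A,1)$, the commutation equivalence between $E_c$ and $E_{c'}$ has invertible mate. So $E_{c'}$ is $\mathcal G$-linear by Lemma 3.3, and $\widetilde W(A)$ is a $(\mathcal G,\mathcal U)$-bimodule. Moreover,
$$E_{c'}\alpha_0=(c'a')_{-1}\simeq(ba')_{-1}=\omega_0\simeq E_c\alpha_0 .$$

A bimodule map out of $\mathcal U$ is an object together with an equivalence between its two $E$-multiples. We thus obtain a bimodule map $\mathcal U\to\widetilde W(A)$ sending $1$ to $\alpha_0$. It induces a $(\mathcal G,\mathcal U)$-bimodule map $\mathcal G\to\widetilde W(A)$. As a map of left modules, this is the equivalence $\Phi$ of §3.2. The last assertion follows from Lemma 3.2. ∎

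In particular, $K$ acts on the generators of $\widetilde W(A)$ by translation in $m$. So $EF+FE=1-K$ is nonzero on its Grothendieck group.

## 6. Gluing along circles

### 6.1. Proof of Theorem C

We prove slightly more, by allowing each cobordism a decoration $d\in H_0(\Sigma;\mathbb Z)$. Decorations add under gluing, and Theorem C is the case $d=0$.

If $\Sigma$ has no closed components, put
$$\mathbf Z(\Sigma,d)=Z\Big(\Sigma^\circ,\ d+\sum_{C\text{ an incoming circle}}[\mathrm{pt}_C]\Big).$$
By Theorem B, it carries commuting left $\mathcal G$-actions at the outgoing circles and right $\mathcal G$-actions at the incoming circles.

If $\Sigma$ is closed and connected, remove a disc $D$ and regard it as a cobordism $S^1\to\varnothing$. Put
$$\mathbf Z(\Sigma,d)=\mathrm{Tr}^0_{\mathcal G}\big(\mathbf Z(D,0)\otimes\mathbf Z(\Sigma\setminus D,d)\big).$$
Extend to disjoint unions by tensor product.

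The strip goes to $\mathrm{Id}_{\mathcal U}$ by definition. The cylinder goes to $\mathrm{Id}_{\mathcal G}$ by Proposition 5.1. So $\mathbf Z$ respects identities, permutations and disjoint unions.

Composition can be performed one boundary component at a time. It therefore remains to prove the following claim.

*If $\bar\Sigma$ is obtained by gluing an outgoing boundary component of $\Sigma$ to an incoming one, then $\mathrm{Tr}^0\,\mathbf Z(\Sigma,d)\simeq\mathbf Z(\bar\Sigma,d)$ as modules over all the remaining algebras.*

By Lemma 3.2, it suffices to find an equivalence that respects the remaining $\mathcal U$-actions. For intervals, this is Proposition 2.1. So suppose an outgoing circle $C$ is glued to an incoming circle $C'$. Closed components already present are tensor factors on both sides, and we ignore them.

**Case 1: no closed component is created.** Then the component containing $C$, or the one containing $C'$, has a boundary circle $C''$ different from both. Suppose it is the component containing $C$. The other case is identical, with left and right exchanged.

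In $\Sigma^\circ$, choose an embedded arc $\gamma$ from the free part of $C$ to the free part of $C''$. A regular neighbourhood of $C\cup\gamma$ is a copy of $A$. It meets the rest of the surface in a single arc $I$, so
$$\Sigma^\circ=A\cup_I\Sigma' .\tag{10}$$

Assign degree $1$ to $A$ and the remaining degree $d'$ to $\Sigma'$. Put $N=Z(\Sigma',d')$. The circle $C'$ still has exactly one stop in $\Sigma'$. So $N$ is a $(\mathcal U,\mathcal G)$-bimodule, with the actions at $I$ and $C'$. Propositions 2.1 and 5.1 give
$$\mathbf Z(\Sigma,d)\simeq\mathcal G\otimes_{\mathcal U}N .$$
This equivalence respects the $\mathcal U$-actions at all stops. By Lemma 3.2, it respects the $\mathcal G$-actions at $C$ and $C'$. Now (2) gives
$$\mathrm{Tr}^0_{\mathcal G}\,\mathbf Z(\Sigma,d)\simeq\mathrm{Tr}^0_{\mathcal U}N.$$

By Proposition 2.1, the right side is the invariant of $\Sigma'$ with $I$ glued to the stop on $C'$. This marked surface is $\bar\Sigma^\circ$. Indeed, once $C$ is glued to $C'$, the annulus $A$ is a collar on $C'$, whose outer stop is attached to $I$.

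The degrees also agree. The unit assigned to $A$ cancels the unit contributed by the incoming circle $C'$.

**Case 2: a closed component is created.** Remove a disc $D$ from the component containing $C$. By Case 1, $\mathbf Z(\Sigma,d)$ is obtained from $\mathbf Z(D,0)\otimes\mathbf Z(\Sigma\setminus D,d)$ by the trace at $\partial D$.

This trace commutes with the trace at $C,C'$, so take the latter first. By Case 1 again, it gives $\mathbf Z(D,0)\otimes\mathbf Z(\bar\Sigma\setminus D,d)$. The remaining trace is $\mathbf Z(\bar\Sigma,d)$ by definition. ∎

### 6.2. Formulas for the unrefined categories

In the situation of (10), put
$$W^\gamma(\Sigma^\circ)=\widetilde W(A)\otimes_{\mathcal U}W(\Sigma').$$
This is $W(\Sigma^\circ)$ with a single extra Alexander grading, which counts crossings of $\gamma$. It carries a $\mathbb Z$-action with coinvariants $W(\Sigma^\circ)$.

**Corollary 6.1.** *For every $k$,*
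$$W_k(\bar\Sigma^\circ)\simeq\big(\mathrm{Tr}_{\mathcal G}\,W^\gamma(\Sigma^\circ)\big)_{k+1}.$$

*Proof.* Combine Proposition 5.1, equation (2) and (W2). ∎

By Theorem A, the quotient of $\mathcal G$ by the right ideal generated by $E$ and $F$ is $\mathrm{QCoh}(X\setminus\{0,\infty\})=\mathcal V$. By Lemma 3.2, this is the right module attached to the disc, up to a shift of degree. So capping a boundary circle is the operation
$$\mathcal V\otimes_{\mathcal G}M=M/\langle\operatorname{im}E,\operatorname{im}F\rangle.\tag{11}$$
In particular, for a closed connected surface, $\mathbf Z(\Sigma,d)$ is this quotient of the $H_1$-graded version of $W_{d+1}(\Sigma\setminus D)$.

**Corollary 6.2 (filling a hole).** *Let $\Sigma^-$ be obtained from a marked surface $\Sigma$ by removing an open disc and placing one stop on the new boundary circle. Let $E,F$ be the functors at that circle. Then*
$$W_{k+1}(\Sigma^-)/\langle\operatorname{im}E,\operatorname{im}F\rangle\simeq W_k(\Sigma)\otimes\mathrm{Mod}_{R[U^{\pm1}]} .$$

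*Proof.* Write $\Sigma^-=A\cup_I\Sigma'$ as in (10). Then $\Sigma'$ is $\Sigma$ with one extra stop. By (W2) and Lemma 3.2,
$$W(\Sigma^-)\simeq W(A)\otimes_{\mathcal U}W(\Sigma')$$
as $\mathcal G$-modules.

Translation on $\widetilde W(A)$ is $\mathcal G$-linear by Lemma 3.2. It acts trivially on the quotient $\mathcal V\otimes_{\mathcal G}\widetilde W(A)=\mathcal V$, where all the arrows of (5) become invertible. Taking coinvariants gives
$$\mathcal V\otimes_{\mathcal G}W(A)=\mathrm{Mod}_{R[U^{\pm1}]},$$
concentrated in degree one. The remaining operator $E$ therefore acts on it by zero.

Finally, $\mathcal V\otimes_{\mathcal U}W(\Sigma')=W(\Sigma)$, by gluing on the disc with one stop. Now apply (11). ∎

### 6.3. The central complexes

In the form given in [SZ], the Manion–Rouquier product is
$$M\circledast N=\mathcal T\otimes_{\mathcal U\otimes\mathcal U}(M\otimes N).$$
Call a complex $M$ *central* if the bigraded $\mathcal U$-bimodules representing $M\circledast-$ and $-\circledast M$ are equivalent.

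**Corollary 6.3.** *A complex is central if and only if its $\mathcal U$-action extends to $\mathcal G$.*

*Proof.* The two bimodules are $\mathrm{Tr}^0_{\mathcal U}(Z(\Delta,0)\otimes M)$, with the trace at $b$, and the same object with $a$ and $c$ exchanged. If they are equivalent, then $M$ is spherical by Lemmas 4.1 and 4.2, exactly as in §4.2.

Conversely, let $M$ be a graded $\mathcal G$-module. By Proposition 5.1, the first bimodule is
$$\mathrm{Tr}^0_{\mathcal G}\big(Z(\Delta\cup A,1)\otimes M\big).$$
The half-rotation of $\Delta\cup A$ exchanges $a$ and $c$. By Lemma 3.2, it is $\mathcal G$-linear at the other boundary circle. It therefore induces the required equivalence. ∎

## References

* [AG] F. Abellán, J. Gödicke, *Sphericalization and the universal spherical adjunction*, arXiv:2605.15037.
* [Au] D. Auroux, *Fukaya categories of symmetric products and bordered Heegaard-Floer homology*, J. Gökova Geom. Topol. 4 (2010); and *Fukaya categories and bordered Heegaard-Floer homology*, Proc. ICM 2010.
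* [BSZ] S. Barkan, J. Steinebrunner, A. Y. Zhang, *Open 2D TFTs admit initial open-closed extensions*, arXiv:2509.02553.
* [CDW] M. Christ, T. Dyckerhoff, T. Walde, *Complexes of stable ∞-categories*, arXiv:2301.02606.
* [DJL] T. Dyckerhoff, G. Jasso, Y. Lekili, *The symplectic geometry of higher Auslander algebras: symmetric products of disks*, Forum Math. Sigma 9 (2021).
* [DKSS] T. Dyckerhoff, M. Kapranov, V. Schechtman, Y. Soibelman, *Spherical adjunctions of stable ∞-categories and the relative S-construction*, arXiv:2106.02873.
* [DM] C. Douglas, C. Manolescu, *On the algebra of cornered Floer homology*, J. Topol. 7 (2014).
* [EPV] A. Ellis, I. Petkova, V. Vértesi, *Quantum gl(1|1) and tangle Floer homology*, Adv. Math. 350 (2019).
* [GHM] B. Gammage, J. Hilburn, A. Mazel-Gee, *Perverse schobers and 3d mirror symmetry*, arXiv:2202.06833.
* [HA] J. Lurie, *Higher Algebra*.
* [Hat] A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991).
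* [Hau] R. Haugseng, *On lax transformations, adjunctions, and monads in (∞,2)-categories*, Higher Structures 5 (2021).
* [HLS] D. Halpern-Leistner, I. Shipman, *Autoequivalences of derived categories via geometric invariant theory*, Adv. Math. 303 (2016).
* [HTT] J. Lurie, *Higher Topos Theory*.
* [LOT] R. Lipshitz, P. Ozsváth, D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).
* [LP] A. Lauda, H. Pfeiffer, *Open-closed strings: two-dimensional extended TQFTs and Frobenius algebras*, Topology Appl. 155 (2008).
* [Ma1] A. Manion, *Decategorified Heegaard Floer theory and actions of both E and F*, arXiv:2303.06462.
* [Ma2] A. Manion, *On the decategorification of some higher actions in Heegaard Floer homology*, arXiv:2203.00094.
* [MR] A. Manion, R. Rouquier, *Higher representations and cornered Heegaard Floer homology*, arXiv:2009.09627.
* [Pe] I. Petkova, *The decategorification of bordered Heegaard Floer homology*, arXiv:1212.4529.
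* [Sy] Z. Sylvan, *Orlov and Viterbo functors in partially wrapped Fukaya categories*, arXiv:1908.02317.
* [SZ] V. Shende, P. Zhou, *Topological algebra of symplectic geometry of symmetric powers*, arXiv:2604.01208.
* [Ti] Y. Tian, *A categorification of U_T(sl(1|1)) and its tensor product representations*, Geom. Topol. 18 (2014).
* [Za] R. Zarev, *Bordered Floer homology for sutured manifolds*, arXiv:0908.1106.
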